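\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\class}{\mathcal A^\Theta}
\newcommand{\wass}{\mathsf W_1}
\newcommand{\sa}{\mathsf a}
\newcommand{\sB}{\mathsf B}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}

\title[Sharp uniqueness thresholds for Vlasov--Poisson]{Sharp uniqueness thresholds for the Vlasov--Poisson system in localized Yudovich spaces}
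\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in every dimension $d\ge2$ and for both signs of the interaction, the growth functions $\Theta$ for which bounded weak solutions of the Vlasov--Poisson system with $\|\rho_f(t)\|_{L^p}\lesssim\Theta(p)$ are unique. For $d\ge3$, the condition $\int^\infty (p\,\Theta(p))^{-1/2}\dd p=+\infty$ of Crippa, Inversi, Saffirio and Stefani is necessary as well as sufficient. In the plane it is not necessary. In the attractive case the exact condition is $\int^\infty\Theta(p)^{-1/2}\dd p=+\infty$, and it yields quantitative stability. In the repulsive case no growth condition is needed: the system is globally well posed for all non-negative data in $L^1\cap L^\infty$, and bounded finite-energy weak solutions are unique. The positive results come from a cancellation in the gradient of the planar field along trajectories. The negative ones come from a cascade of fast beams and slow packets.
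\end{abstract}

\maketitle

\section{Introduction}

\subsection{Framework}
Let $d\ge2$, $T\in(0,+\infty)$ and $\kappa\in\{-1,+1\}$. We study the \emph{Vlasov--Poisson system}
\begin{equation}\label{vp}
\partial_tf+v\cdot\nabla_xf+E_f\cdot\nabla_vf=0,\qquad E_f=\kappa K*\rho_f,\qquad \rho_f=\int_{\R^d}f\dd v,\qquad f(0)=f_0,
\end{equation}
on $(0,T)\times\R^{2d}$, where $K(x)=x/|x|^d$. The interaction is repulsive for $\kappa=1$ and attractive for $\kappa=-1$. A \emph{weak solution} is a non-negative $f\in L^\infty([0,T];L^1(\R^{2d}))$, with $fE_f\in L^1_\loc$, which solves \eqref{vp} in the sense of distributions. We always take its weakly continuous representative, and call it \emph{bounded} if $f\in L^\infty$.

Global classical solutions were obtained by Ukai--Okabe \cite{UO} for $d=2$, and by Pfaffelmoser \cite{P} and Lions--Perthame \cite{LP} for $d=3$. Uniqueness of weak solutions was proved by Robert \cite{R} for compactly supported solutions, by Loeper \cite{L} for bounded $\rho_f$, and by Miot \cite{M} when $\|\rho_f\|_{L^p}\lesssim p$. Holding--Miot \cite{HM} added stability estimates. Crippa, Inversi, Saffirio and Stefani \cite{CISS} reached the second-order Osgood condition \eqref{O1} below, which allows $\|\rho_f\|_{L^p}\lesssim p(\log p)^2$, and Junn\'e--Rege \cite{JR} treated other Wasserstein distances in that setting. Nguyen \cite{N} proved local well-posedness under a H\"older condition in velocity, and Iacobelli \cite{I} proved non-uniqueness for a forced one-dimensional equation.

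The work closest to ours is that of Huang, Wu and Xiong \cite{HWX}. For $d=3$ and bounded data with $(\int|v|^mf_0)^{1/m}\lesssim m^a$ as $m\to\infty$, they prove uniqueness if $a\le1/3$ and construct non-unique solutions if $a>1/3$. In terms of the density, uniqueness thus fails for $\|\rho_f\|_{L^p}\lesssim p^{1+\e}$, which leaves a gap with \eqref{O1}. They also announce, without a precise statement or a proof, that the sign of the interaction is decisive in the plane \cite[Rem.~1.4]{HWX}.

\subsection{Yudovich spaces and Osgood conditions}
A \emph{growth function} is any non-decreasing $\Theta\colon[1,+\infty)\to(0,+\infty)$. Following \cite{CISS}, we set $\|\rho\|_{L^p_\ul}=\sup_x\|\rho\|_{L^p(B_1(x))}$ and we write $f\in\class$ if
\[
\operatorname*{ess\,sup}_{t\in[0,T]}\ \sup_{p\ge1}\frac{\|\rho_f(t)\|_{L^p_\ul}}{\Theta(p)}<+\infty .
\]
Two conditions on $\Theta$ are relevant:
\begin{align}
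\int_1^\infty\frac{\mathrm dp}{\sqrt{p\,\Theta(p)}}&=+\infty,\label{O1}\\
\int_1^\infty\frac{\mathrm dp}{\sqrt{\Theta(p)}}&=+\infty.\label{O2}
\end{align}
Under the concavity assumption made in \cite{CISS}, \eqref{O1} is equivalent to the Osgood condition used there. Condition \eqref{O2} is weaker by a full power of $p$, since it allows $\Theta(p)=p^2(\log p)^2$ for large $p$. We say that \emph{uniqueness holds for $\Theta$} if any two bounded weak solutions in $\class$ with the same datum coincide.

\begin{theorem}[Classification]\label{t:class}
Let $\Theta$ be a growth function.
\begin{enumerate}
\item If $d\ge3$ and $\kappa=\pm1$, uniqueness holds for $\Theta$ if and only if \eqref{O1} holds.
\item If $d=2$ and $\kappa=-1$, uniqueness holds for $\Theta$ if and only if \eqref{O2} holds.
\item If $d=2$ and $\kappa=1$, uniqueness holds for every $\Theta$.
\end{enumerate}
\end{theorem}

This follows from the next three theorems. The scaling $f\mapsto c^{-d}f(t,x/c,v/c)$ preserves \eqref{vp} and $\class$, so the total mass can always be normalized.

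\subsection{Stability}
We denote by $\wass$ the $1$-Wasserstein distance on $\R^{2d}$.

\begin{theorem}[Stability]\label{t:stab}
Let $\kappa=\pm1$ and let $f_1,f_2\in\class$ be weak solutions of mass one. Assume that either
\begin{enumerate}
\item[(a)] \eqref{O1} holds, or
\item[(b)] $d=2$, $f_1$ is bounded and \eqref{O2} holds.
\end{enumerate}
Then
\[
\sup_{t\in[0,T]}\wass(f_1(t),f_2(t))\le\Omega\big(\wass(f_1(0),f_2(0))\big),
\]
where $\Omega(0)=\Omega(0^+)=0$ and $\Omega$ depends only on $d,T,\Theta$ and on the assumed bounds. In case \textup{(b)}, if $\Theta$ is bounded then $\Omega$ is linear.
\end{theorem}

Case (a) is the stability theorem of \cite{CISS}, with the concavity and Lagrangian assumptions removed. The new point is case (b). It rests on the fact that, in the plane, the gradient of the field of a passing particle is a time derivative along the motion, up to a local term and an integrable error. This removes the logarithm which the Calder\'on--Zygmund kernel $\nabla K$ normally costs.

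\subsection{Well-posedness of the planar repulsive system}
The local term just mentioned has the sign of $\kappa$. For $\kappa=1$ it is defocusing, so that trajectories have no conjugate points for short times, and much more is true.

\begin{theorem}[Well-posedness in $L^1\cap L^\infty$]\label{t:rep}
Let $d=2$, $\kappa=1$ and $0\le f_0\in L^1\cap L^\infty(\R^4)$. For every $T>0$ there is exactly one bounded weak solution such that
\begin{equation}\label{cls}
\rho_f\in L^1([0,T];L^p_\ul(\R^2))\quad\text{for some }p>2.
\end{equation}
It satisfies $\rho_f\in L^1([0,T];L^{9/4}(\R^2))$. On bounded subsets of $L^\infty$, the map $f_0\mapsto f$ is continuous from $L^1$ to $C([0,T];L^1)$. Moreover, every bounded weak solution with $\sup_t\int|v|^2f\dd x\dd v<+\infty$ satisfies \eqref{cls}. In particular, such solutions are unique.
\end{theorem}

No moment and no regularity of $f_0$ is required. The last assertion is false for $d=3$ by \cite{HWX}, and for $d=2$, $\kappa=-1$ by the next result.

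\subsection{Non-uniqueness}

\begin{theorem}[Non-uniqueness]\label{t:non}
Assume that either $d\ge3$, $\kappa=\pm1$ and \eqref{O1} fails, or $d=2$, $\kappa=-1$ and \eqref{O2} fails. For every $m\in\mathbb N$ there are two distinct bounded weak solutions $f^1,f^2$ with the same datum and such that
\begin{equation}\label{bounds}
\|\rho_{f^i}(t)\|_{L^p(\R^d)}\le C\,\Theta(p),\qquad\int(1+|x|+|v|)^mf^i(t)\dd x\dd v\le C
\end{equation}
for all $p\ge1$ and $t\in[0,T]$. Each of them is transported by the regular Lagrangian flow of its own field.
\end{theorem}

The architecture of the proof is that of \cite{HWX}: fast beams amplify cyclically a perturbation of slow packets, a dipole field passes it to the next scale, and one takes a limit of finite cascades. Our implementation uses parallel beams placed far apart, a sawtooth force acting for a bounded number of cycles, and data selected by means of both flows. No result of \cite{HWX} is used. Fast particles also serve to create prescribed fields in the work of Glass \cite{G}.

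Two questions are left open. Our examples are sharp for the density but not for the growth of velocity moments, so they do not contain the moment statement of \cite{HWX}. For $d=2$ and \emph{unbounded} $f$, we do not know whether \eqref{O1} is necessary.

\subsection{Organization of the paper}
Section~\ref{s:plane} studies planar trajectories. Section~\ref{s:casc}, which is independent of it, builds finite cascades. The theorems are proved in Section~\ref{s:proofs}.

\section{The gradient of the planar field along trajectories}\label{s:plane}

\subsection{Notation}
We use the \emph{superposition principle} \cite[Th.~3.4]{AC} in the following form, valid in any dimension. If $f$ is a weak solution with $E_f\in L^1_tL^\infty_x$, there is a finite measure $\boldsymbol\eta_f$ on the solutions of $\ddot\gamma=E_f(t,\gamma)$ whose image under $\gamma\mapsto(\gamma(t),\dot\gamma(t))$ is $f(t)$ for every $t$.

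In the rest of this section $d=2$. We set
\[
\sa_f(t)=\sup_{x}\int\frac{\rho_f(t,y)}{|x-y|}\dd y,
\]
so that $|E_f|\le\sa_f\le C_p(\|\rho_f\|_{L^1}+\|\rho_f\|_{L^p_\ul})$ for $p>2$. For $\e>0$ we let
\[
\langle y\rangle=(|y|^2+\e^2)^{1/2},\qquad j_\e(y)=\frac{\e^2}{\pi\langle y\rangle^4},\qquad K_\e(y)=\frac y{\langle y\rangle^2},\qquad h(y,u)=\frac1{|y|(|u|^2+|y|)}.
\]
Then $j_\e$ is a probability density, $K_\e=K*j_\e$ and $\dv K_\e=2\pi j_\e$.

\subsection{A cancellation}

\begin{lemma}[Cancellation]\label{l:canc}
Let $Y\in W^{2,1}([0,T];\R^2)$, $U=\dot Y$, and let $\e=\e(t)>0$ be absolutely continuous. Then
\begin{equation}\label{canc}
\nabla K_\e(Y)=\frac{\mathrm d\psi}{\mathrm dt}+2\pi j_\e(Y)\,\frac{U^\perp\otimes U^\perp}{|U|^2+\langle Y\rangle}+\mathcal R\quad\text{a.e.},
\end{equation}
where $\psi$ is an absolutely continuous symmetric matrix and
\[
|\psi|\le C|U|\,h(Y,U),\qquad|\mathcal R|\le C\big(1+|\dot U|+|U||\dot\e|/\e\big)\,h(Y,U).
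\]
\end{lemma}

\begin{proof}
Write $a\odot b=a\otimes b+b\otimes a-(a\cdot b)I$. For a symmetric $2\times2$ matrix $H$, a computation in the basis $U,U^\perp$ gives
\[
(HU)\odot U=|U|^2H-(\tr H)\,U^\perp\otimes U^\perp .
\]
Let $H=\nabla K_\e(Y)$, $q=|U|^2+\langle Y\rangle$ and $\psi=q^{-1}K_\e(Y)\odot U$. Then \eqref{canc} holds with
\[
\mathcal R=\frac{\langle Y\rangle H}{q}-\frac{K_\e\odot\dot U+\dot\e\,\partial_\e K_\e\odot U}{q}+\frac{\dot q}{q^2}\,K_\e\odot U .
\]
The bounds follow from $|K_\e|+\langle Y\rangle|H|+\e|\partial_\e K_\e|\le C/\langle Y\rangle$, $|\dot q|\le2|U||\dot U|+|U|+|\dot\e|$ and $q\ge\max\{|U|^2,\e\}$.
\end{proof}

\begin{lemma}[Weights]\label{l:w}
If $\|f(t)\|_{L^1}+\|f(t)\|_{L^\infty}\le M$, then for all $x,v\in\R^2$
\[
\int h(y,u)f(t,x-y,v-u)\dd y\dd u\le C_M,\qquad\int|u|h(y,u)f(t,x-y,v-u)\dd y\dd u\le C_M\sqrt{1+\sa_f(t)}.
\]
\end{lemma}

\begin{proof}
For $|y|\ge1$ both weights are at most $1$. On $\{|y|\le1\}$ we have $h\in L^{5/4}$, because $\int h^{5/4}\dd u=C|y|^{-3/2}$. This gives the first bound. Next, $|u|h\le(|y||u|)^{-1}$ and $\int f|u|^{-1}\dd u\le C\sqrt{M\rho_f}$. Finally, $\int_{|y|\le1}\sqrt{\rho_f(x-y)}\,|y|^{-1}\dd y\le C\sqrt{\sa_f}$ by the Cauchy--Schwarz inequality.
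\end{proof}

\subsection{Absence of conjugate points}\label{ss:conj}
Let $\kappa=1$. Let $f_1,f_2$ be weak solutions with $\|f_i(t)\|_{L^1}+\|f_i(t)\|_{L^\infty}\le M$ and $\sa=\sa_{f_1}+\sa_{f_2}\in L^1(0,T)$. Fix $\theta\in[0,1]$ and $\e>0$, and set
\[
\rho=(1-\theta)\rho_{f_1}+\theta\rho_{f_2},\qquad E=K_\e*\rho .
\]
The field $E$ is smooth in $x$, with bounded derivatives, and $|E|\le\sa$. We call an interval $I$ \emph{short} if $\int_I(1+\sa)\le c_M$, where $c_M\in(0,1)$ is fixed in the next proof. Let $(X,V)(t,z)$ be the measure-preserving flow of $(v,E)$ starting at time $\min I$, and let $G(t,s)=\partial X(t)/\partial V(s)$, the derivative being taken with $X(s)$ fixed.

\begin{lemma}[No conjugate points]\label{l:conj}
If $I$ is short and $s\ne t$ are in $I$, then $|G(t,s)^{-1}|\le2/|t-s|$. Consequently, $V(s)\mapsto X(t)$ is a diffeomorphism of $\R^2$ for each fixed $X(s)$, and $z\mapsto(X(s),X(t))$ is a diffeomorphism of $\R^4$ whose Jacobian has modulus $\det G(t,s)\ge|t-s|^2/4$.
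\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:canc} to $Y=X-\gamma$, for which $|\dot U|\le2\sa$, and integrate with respect to $(1-\theta)\boldsymbol\eta_{f_1}+\theta\boldsymbol\eta_{f_2}$. By Lemma~\ref{l:w},
\[
\nabla E(t,X(t))=\dot B+P+R,\qquad B=B^{\mathsf T},\qquad P\ge0,\qquad\beta:=|B|+|B|^2+|R|\le C_M(1+\sa).
\]
We choose $c_M$ so that $\int_I\beta\le1/10$. By time reversal we may assume $s<t$.

Let $\ddot\xi=\nabla E(t,X)\xi$ with $\xi(s)=0$ and $|\dot\xi(s)|=1$. We must show that $|\xi(t)|\ge(t-s)/2$. Set $\pi=\dot\xi-B\xi$, so that $\dot\pi=-B\pi+(P+R-B^2)\xi$ and
\[
\frac{\mathrm d}{\mathrm dt}(\xi\cdot\pi)=|\pi|^2+\xi\cdot(P+R-B^2)\xi .
\]
With $r=|\xi|$, $q=\xi\cdot\pi/r$ and $b=\xi\cdot B\xi/r^2$, we get
\[
\dot r=q+br,\qquad\dot q\ge-bq-\beta r,\qquad r(s)=0,\qquad q(s^+)=1 .
\]
Let $Q(t)=\sup_{(s,t]}q\ge1$. As long as $q>0$ we have $0<r\le2Q$, hence $\dot q\ge-3\beta Q$, hence $q(t)\ge\frac7{10}Q(t)$. So $q\ge\frac7{10}$ throughout, and $r(t)\ge\frac7{10}e^{-1/10}(t-s)\ge(t-s)/2$. The remaining assertions follow from Hadamard's global inversion theorem and the measure-preserving property.
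\end{proof}

In the next two lemmas $I$ is short, $g\ge0$ and $\|g\|_{L^1}+\|g\|_{L^\infty}\le M$. The first is a variant of the kinetic Strichartz estimates \cite{CP,BBGL}.

\begin{lemma}[Dispersion]\label{l:disp}
The density $\sigma(t)=X(t,\cdot)_\#g$ satisfies $\int_I\|\sigma(t)\|_{L^{9/4}}\dd t\le C_M|I|^{3/7}$.
\end{lemma}

\begin{proof}
Let $A\subset I\times\R^2$ have sections with $|A_t|\le\mathsf m$. Put $\chi_t(z)=\mathbf 1_{A_t}(X(t,z))$ and $\Upsilon=\int_I\chi_t\dd t$. Then
\[
\Upsilon^{7/2}=\frac{35}4\iint_{s<t}\chi_s\chi_t\Big(\int_s^t\chi\Big)^{3/2}\dd s\dd t\le\frac{35}4\iint_{s<t}\chi_s\chi_t\,(t-s)^{3/2}\dd s\dd t .
\]
By Lemma~\ref{l:conj}, $\int\chi_s\chi_t\dd z\le4\mathsf m^2(t-s)^{-2}$. Therefore
\[
\iint_A\sigma\le\|g\|_{L^{7/5}}\|\Upsilon\|_{L^{7/2}}\le C_M\mathsf m^{4/7}|I|^{3/7}.
\]
Now let $\varphi\ge0$ satisfy $\|\varphi(t)\|_{L^{9/5}}\le1$ for all $t$. We have $\varphi\le1+\sum_{j\ge0}2^{j+1}\mathbf 1_{\{\varphi>2^j\}}$, and the $j$-th set has sections of measure at most $2^{-9j/5}$. Hence $\iint\varphi\sigma\le M|I|+C_M|I|^{3/7}\sum_j2^{-j/35}$. We conclude by duality.
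\end{proof}

The second lemma adapts the Bishop--Gromov volume comparison, in the spirit of its integral versions \cite{PW}.

\begin{lemma}[Response]\label{l:resp}
Let $D=\int_I\|\rho(t)\|_{L^2}\dd t$. For $s<t$ in $I$ and $\varphi,\chi\in L^2(\R^2)$,
\[
\int|\varphi(X(t))|\,|G(t,s)|\,|\chi(X(s))|\,g\dd z\le C_M(1+D^2)\|\varphi\|_{L^2}\|\chi\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Let $\tau=t-s$ and $w=\sqrt{\det G(t,s)}$. In two dimensions $|G|=w^2|G^{-1}|$, so $|G|\le2w^2/\tau$. On $\{w\le2\tau\}$ this gives $|G|\le4w$. By the Cauchy--Schwarz inequality and the change of variables $(x,y)=(X(t),X(s))$, this set contributes at most $4\|g\|_{L^2}\|\varphi\|_{L^2}\|\chi\|_{L^2}$. The set $\{w>2\tau\}$ contributes at most
\begin{equation}\label{schur}
\frac{2M}\tau\iint_{\mathcal B}|\varphi(x)||\chi(y)|\dd x\dd y,
\end{equation}
where $\mathcal B$ is its image under the same change of variables.

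Fix $s$ and $X(s)=y$, and regard $w$ as a function of time and of $v=V(s)$. Since $\nabla E$ is symmetric, so is $A=\dot GG^{-1}$, and $\dot A+A^2=\nabla E$. From $\dot w=\frac12(\tr A)w$ and $(\tr A)^2\le2\tr A^2$ we get
\[
\ddot w\le\tfrac12(\dv E)\,w=\pi\,(j_\e*\rho)(X)\,w,\qquad w(s)=0,\qquad\dot w(s)=1 .
\]
At each time, the $L^2(\mathrm dv)$ norm of $(j_\e*\rho)(X)\,w$ equals $\|j_\e*\rho\|_{L^2}$, because $w^2$ is the Jacobian of $v\mapsto X$. Integrating twice, we find $\|(w(t)-\tau)_+\|_{L^2(\mathrm dv)}\le\pi\tau D$. Thus
\[
|\{x:(x,y)\in\mathcal B\}|=\int_{\{w>2\tau\}}w^2\dd v\le4\pi^2\tau^2D^2 .
\]
The flow preserves measure, so $\det G(s,t)=\det G(t,s)$, and time reversal gives the same bound for the sections with $x$ fixed. By Schur's test, \eqref{schur} is at most $8\pi^2M\tau D^2\|\varphi\|_{L^2}\|\chi\|_{L^2}$.
\end{proof}

\section{A finite cascade of beams and packets}\label{s:casc}

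In this section we work under the assumptions of Theorem~\ref{t:non} and prove the following.

\begin{proposition}[Finite cascades]\label{p:casc}
There are $C,P>0$ and $\varphi\in C_c^\infty(\R^{2d})$ with the following property. For every large $N$ there are weak solutions $f^1_N,f^2_N\le C$ satisfying \eqref{bounds}, and a time $t_N\in(0,T)$, such that
\[
\lim_{N\to\infty}\|f^1_N(0)-f^2_N(0)\|_{L^1}=0,\qquad\Big|\int\varphi\,\big(f^2_N(t_N)-f^1_N(t_N)\big)\dd x\dd v\Big|=P .
\]
\end{proposition}

The data consist of \emph{levels}. Level $n$ contains a thin fast beam and a slow packet. During a short time window, the field of the beam amplifies the difference between the two solutions inside the packet. This difference then acts as a dipole on the packet of level $n-1$.

\subsection{Notation}
We write $x=(x',x_d)$. We fix a smooth $\zeta\colon\R\to[0,1]$ with $\zeta=1$ on $(-\infty,1]$ and $\zeta=0$ on $[2,+\infty)$. For $\eta\in(0,1]$ let $h_\eta(y)=\max\{|y|,\eta\}^{-d}$. The field $y\,h_\eta(y)$ equals $K$ outside $B_\eta$ and has gradient bounded by $Ch_\eta$. It follows that
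\begin{equation}\label{ker}
|K(y)-K(\tilde y)|\le C|y-\tilde y|\big(h_\eta(y)+h_\eta(\tilde y)\big)+(|K|\mathbf 1_{B_\eta})(y)+(|K|\mathbf 1_{B_\eta})(\tilde y).
\end{equation}
We combine this with $h_\eta*\rho\le C\|\rho\|_{L^\infty}\log(e/\eta)+\|\rho\|_{L^1}$ and $(|K|\mathbf 1_{B_\eta})*\rho\le C\eta\|\rho\|_{L^\infty}$.

Let $p_n=(3/2)^n$, $\mu_n=e^{p_n}$ and
\[
\Theta_n=\min_{0\le j\le n}\Theta(p_j)\Big(\frac{p_n}{p_j}\Big)^3,\qquad\lambda_n^2=\begin{cases}p_n\Theta_n&\text{if }d\ge3,\\ \Theta_n&\text{if }d=2.\end{cases}
\]
Failure of \eqref{O1} implies $\sum_j(p_j/\Theta(p_j))^{1/2}<\infty$, and failure of \eqref{O2} implies $\sum_jp_j\Theta(p_j)^{-1/2}<\infty$. Bounding $\Theta_n^{-1/2}$ by the sum over $j\le n$, we get in both cases
\begin{equation}\label{sum}
\sum_np_n/\lambda_n<+\infty .
\end{equation}
Moreover $\Theta_n\to\infty$, and $\Theta_n\le C\Theta(p)\max\{1,p_n/p\}^3$ for all $p\ge1$.

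We omit the index $n$ when no confusion arises. With integers $L,J$ to be chosen, we set
\begin{gather*}
R=\mu^4,\qquad V=R^{2d},\qquad w=\Theta_n^{1/d},\qquad\ell=\mu^{-L},\qquad r=2\mu^2\ell,\\
\nu=\mu^{-10},\qquad\Gamma=\mu^{3/10},\qquad k=\Gamma/\ell,\qquad\e=\Gamma^{-2J}.
\end{gather*}
We first take $L$ so large that
\begin{equation}\label{Lchoice}
r^{d-1}V^{m+1}\le\mu^{-6d},\qquad\mu^3rV\le\ell^{1/2}.
\end{equation}
Lemma~\ref{l:model} below provides a cycle length $S\in[1,C\log\mu]$. Let $\tau=JS/\lambda$. By \eqref{sum} there is a summable sequence $\sigma_n>0$ with $\tau_n+\tau_{n+1}=o(\sigma_n)$. We put
\[
\Xi_n=\Gamma^{J-1}\mu\sigma\e/\lambda,\qquad P_n=\e_{n-1}R_n^d/(d-1).
\]
Constants $C$ do not depend on $n$ or $N$, and $o(1)$ refers to $n\to\infty$, uniformly in $N$. In particular $\Theta_n$, $\lambda$, $w$ and $\sigma^{\pm1}$ are $\mu^{o(1)}$.

Up to powers of $\mu_n$ that do not depend on $J$, the numbers $\Xi_n$, $P_n$, $\Xi_{n+1}$, $\e_n$, $\Xi_{n+2}$ equal $\Gamma_n^{-J}$ raised to the powers $1$, $\frac43$, $\frac32$, $2$, $\frac94$. So we can fix $J\ge5$ such that, for large $n$,
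\begin{equation}\label{Jchoice}
\begin{gathered}
\nu\ell^{2d}\Xi_n\ge4\mu P_n,\qquad\Xi_n\le\mu^{-2}\ell,\\
\mu^2\e_n\le\Xi_{n+1}\le\mu^{-1}\Xi_n,\qquad\mu_{n+2}\Xi_{n+2}+\mu\e_n^2\le\mu^{-2d}\e_n .
\end{gathered}
\end{equation}
We only use levels $n\ge n_0$, where $n_0$ is large and is chosen last.

\subsection{The model field}
Let $g$ be a smooth, odd, $1$-periodic function with
\[
g(x)=x\ \text{ for }|x|\le\tfrac12-\mu^{-1/10},\qquad|g|\le1,\qquad|g'|\le C\mu^{1/10},\qquad|g''|\le C\mu^{1/5}.
\]
Let $\theta(s)=\mu^{-1/5}$ for $s\in[0,\mu^{-1/2}]+S\mathbb Z$, and $\theta(s)=0$ otherwise. Thus $\mu\int_0^S\theta=\Gamma$.

\begin{lemma}[Model]\label{l:model}
There are $S\in[1,C\log\mu]$, a diagonal matrix $A(s)=\diag(\alpha(s),A_\perp(s))$ with $|A|\le C$, and a density $\varrho(s,y')\ge0$ on $\R^{d-1}$, both $S$-periodic and piecewise constant in $s$ with $O(\log\mu)$ jumps per period, such that the following hold.
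\begin{enumerate}
\item $\alpha=-1$ on $[0,1]$. There are solutions $u_1,u_2$ of $u''=\alpha u$, with $u_i^2+(u_i')^2\le1$ on $[0,S]$, such that between $s=0$ and $s=S$ the pair $(u_1,\mu u_1')$ goes from $(1,0)$ to $(0,-1)$, and $(u_2,\mu u_2')$ goes from $(0,1)$ to $(1,0)$.
\item The propagators of $y''=A_\perp y$ between times in $[0,JS]$ have norm at most $\mu^{o(1)}$.
\item $\varrho(s,\cdot)\le C\Theta_n$ is supported in $\overline B_r$ and is $(\mu/\ell)$-Lipschitz. Regarded as a density on $\R^d$ independent of $y_d$, it generates on $\{|y|\le\mu\ell\}$, up to an additive constant, the field $\lambda^2\mathcal F$, where
\[
\mathcal F(s,y)=A(s)y+\theta(s)k^{-1}g(ky_1)\,e_1 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), it suffices that $\alpha=-1$ on $[0,1]$, that the propagator of $(u,u')$ over $[0,S]$ be $\mathsf M=\left(\begin{smallmatrix}0&\mu\\-1/\mu&0\end{smallmatrix}\right)$, and that all intermediate propagators have norm at most $\mu$. Indeed, $(u_2,u_2')$ then has norm $1/\mu$ at $s=0$, and $(u_1,u_1')$ has norm $1/\mu$ at $s=S$. For (3), note that a density independent of $y_d$ generates the $(d-1)$-dimensional gradient field with divergence $\kappa|\mathbb S^{d-1}|\varrho$.

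\emph{Case $d=2$, $\kappa=-1$.} A quarter period of $u''=-\omega^2u$ has propagator $\mathsf R_\omega=\left(\begin{smallmatrix}0&1/\omega\\-\omega&0\end{smallmatrix}\right)$, and $\mathsf R_\omega\mathsf R_1=-\diag(1/\omega,\omega)$. Let $i=\lceil\log\mu\rceil$ and $\omega^{2i}=\mu$. Then $\mathsf M=\mathsf R_1(\mathsf R_\omega\mathsf R_1)^{2i}$, and this product defines $\alpha\in\{-1,-\omega^2\}$. Propagators within one quarter period have norm at most $1$ or $\omega$, respectively. We take $A_\perp=0$ and
\[
\varrho=-\frac{\lambda^2}{2\pi}\big(\alpha(s)+\theta(s)g'(ky_1)\big)\,\zeta\Big(\frac{|y_1|}{\mu\ell}\Big).
\]
This is non-negative, since $\theta|g'|\le C\mu^{-1/10}$.

\emph{Case $d\ge3$.} The value $\alpha=-1$ generates rotations. The value $\alpha=1$, kept for a time $\log\mu$, generates a matrix with singular values $\mu^{\pm1}$. By the singular value decomposition, $\mathsf M$ is obtained from three phases $\alpha=-1,1,-1$, the first and last of length in $[1,1+2\pi]$. Let $\mathcal G$ be the periodic primitive of $g$ with $\mathcal G(0)=0$. For $\gamma\in(0,1)$ set
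\[
U=(\alpha-\kappa\gamma)\frac{y_1^2-y_2^2}2\,\zeta\Big(\frac{\log(|y'|/\ell)}{\log\mu}\Big)+\frac\theta{k^2}\,\mathcal G(ky_1)\,\zeta\Big(\frac{|y'|}{\mu\ell}\Big).
\]
Since $y_1^2-y_2^2$ is harmonic, $|\Delta U|\le C_0/\log\mu$ with $C_0$ independent of $\gamma$. We take $\gamma=C_0/\log\mu$ and
\[
\varrho=\frac{\lambda^2}{|\mathbb S^{d-1}|}\Big(\kappa\Delta U+(d-1)\gamma\,\zeta\Big(\frac{|y'|}{\mu^2\ell}\Big)\Big)\in[0,C\Theta_n].
\]
By Newton's theorem, its field for $|y|\le\mu\ell$ is $\lambda^2(\nabla U+\kappa\gamma y')$. This gives (3) with $A_\perp=\diag(-\alpha+2\kappa\gamma,\kappa\gamma,\dots,\kappa\gamma,0)$. The first transverse equation is oscillatory except during a bounded time per cycle. The others grow at most like $\exp(C\sqrt{\log\mu})$ on $[0,JS]$. This gives (2).

In both cases $|\nabla\varrho|\le C\lambda^2k\le\mu/\ell$.
\end{proof}

\subsection{Choice of the data}
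Fix $N>n_0$. The levels are $n_0\le n\le N+1$. We set
\[
a_{N+1}=b_{N+1}=b_{N+2}=0,\qquad a_n=b_{n+1}+\sigma_n,\qquad b_n=a_n+\tau_n\quad(n\le N),
\]
so that $b_n=o(1)$ and $b_{n_0}<T$. The \emph{window} $[a_n,b_n]$ consists of $J$ \emph{cycles} of length $S/\lambda$, numbered $j=0,\dots,J-1$. In it we use the rescaled time $s=\lambda(t-a_n)$. Let $\omega^j=\Gamma^{j+1-J}\Xi$. Let $\omega_n(t)=\omega^j$ in cycle $j$, and $\omega_n(t)=\omega^0$ for $t\le a_n$. Note that
\[
\omega^0=\mu\sigma\e/\lambda=\mu^{1+o(1)}\e,\qquad\omega^{J-1}=\Xi .
\]
Call $a_n$, $b_n$ and the jump times of $\varrho$ in the window \emph{switching times}. Let $\vartheta(t)\in[0,1]$ be continuous, equal to $0$ within $\ell^{1/2}$ of the switching times, and equal to $1$ at distance at least $2\ell^{1/2}$ from them.

Level $n$ will live in the cylinder $\mathcal C_n=\{|x'-R_ne_1|\le\mu_n\}$. Distinct cylinders $\mathcal C_j,\mathcal C_n$ are at distance at least $\frac12\max\{R_j,R_n\}$. Let $\mathcal K$ be the set of pairs $(E^1,E^2)$ of fields on $[0,T]\times\R^d$ such that $|E^i|\le1$, $|E^i|\le\mu_n^{-3}$ on $\mathcal C_n$ for each level $n$, and $E^i$ has modulus of continuity $C_N\,\delta\log(e+1/\delta)$ in $(t,x)$. This set is convex, and compact for locally uniform convergence. We now associate a datum $f_0$ with each pair in $\mathcal K$.

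Let $X^i(t,z)$ solve $\ddot X^i=E^i(t,X^i)$, starting from the \emph{label} $z=(x,v)$. There is one exception: for labels of level $N+1$, $X^2$ starts from $(x+\kappa^{N+1}\Xi_{N+1}e_1,v)$. We put
\[
\xi=X^2-X^1,\qquad c_n(t)=X^1(t,(R_ne_1,0)).
\]

\emph{Beams} ($n\le N$). Let $\sB_n$ be the set of labels with $|v-Ve_d|\le w$ such that, at some $t_*\in[a_n,b_n]$, the vector $y_*=X^1(t_*)-c_n(t_*)$ satisfies $(y_*)_d=0$ and $|y_*|\le r$. The time $t_*$ is unique. On $\sB_n$ we set
\begin{equation}\label{beam}
f_0=|B_w|^{-1}\,\vartheta(t_*)\,\varrho\big(\lambda(t_*-a_n),y_*'\big)\,\zeta\big(|\xi(t_*)|/r\big).
\end{equation}

\emph{Packets.} Let $\sQ_n$ be the set of labels such that $y=X^1-c_n$ satisfies, at time $a_n$,
\[
|y_i|\le\ell\ \ (i\ge1),\qquad|\dot y_1|\le\lambda\ell/\mu,\qquad|\dot y_i|\le\lambda\ell\ \ (i\ge2).
\]
Its measure is at least $\ell^{2d}/\mu$. For $n\le N$, on $\sQ_n$ we set
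\begin{align*}
W&=\zeta\Big(\sup_{t\le b_n}\frac{|\xi(t)|+|\dot\xi(t)|/\lambda}{2\omega_n(t)}\Big)\,\zeta\Big(\frac{|\xi(b_n)-\kappa^n\Xi e_1|+|\dot\xi(b_n)|}{\Xi/4}\Big),\\
f_0&=\nu W\,\frac{P_n}{\max\{P_n,\ \nu\int_{\sQ_n}W\kappa^n\xi_1(b_n)\dd z\}}.
\end{align*}
On $\sQ_{N+1}$ we let $f_0$ be the constant $P_{N+1}/(\Xi_{N+1}|\sQ_{N+1}|)$, which is at most $\nu_{N+1}$ by \eqref{Jchoice}. Off all these sets, $f_0=0$.

Let $\sP_n=\sQ_n\cap\{f_0>0\}$. By construction, $f_0\le\nu$ on $\sP_n$, the mass of $\sP_n$ is at most $2P_n/\Xi_n$, and
\begin{equation}\label{sel}
|\xi|+|\dot\xi|/\lambda\le4\omega_n\ \text{ on }[0,b_n],\qquad|\xi(b_n)-\kappa^n\Xi e_1|+|\dot\xi(b_n)|\le\Xi/2\qquad\text{on }\sP_n,
\end{equation}
where $\omega_{N+1}=\Xi_{N+1}$. We say that level $n$ is \emph{saturated} if $\int_{\sP_n}\kappa^n\xi_1(b_n)f_0\dd z=P_n$. Level $N+1$ is saturated. Finally, we define $f^i(t)=(X^i(t),\dot X^i(t))_\#f_0$.

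\begin{lemma}[Size]\label{l:size}
For every pair in $\mathcal K$ we have $f^i\le C$. Under both flows, the labels in $\sB_n\cup\sQ_n$ stay in $\mathcal C_n$. Level $n$ has mass at most $\mu^{-5d}V^{-m}$ and spatial density at most $C\Theta_n$. This density is at most $\mu^{-2}$ unless $t\in[a_n,b_n]$ and $|x-c_n(t)|\le\ell^{1/2}$.
\end{lemma}

\begin{proof}
Since $|E^i|\le\mu^{-3}$ on $\mathcal C_n$, labels in $\sQ_n$ stay in $\{|x-Re_1|\le1,\ |v|\le1\}$. Labels in $\sB_n$ keep $|v-Ve_d|\le2w$ and $|x'-Re_1|\le Cw$. Since $f_0\le C$ on the beam and $f_0\le\nu$ on the packet, their densities are at most $C\Theta_n$ and $C\nu$.

The beam labels with $t_*\in[t,t+r/V]$ lie, at time $t$, within $Cr$ of $c_n(t)$. Their mass is thus at most $C\Theta_nr^d$, and the beam has mass at most $C\Theta_nr^{d-1}V$. The packet has mass at most $r^{d-1}$. The mass bound follows from \eqref{Lchoice}.

Let $t\notin[a_n,b_n]$ or $|x-c_n(t)|>\ell^{1/2}$, and consider a beam particle at $(x,v)$ at time $t$, in either flow. By \eqref{beam}, it is within $3r$ of $c_n$ at time $t_*$. By the choice of $\vartheta$ and \eqref{Lchoice}, $|t-t_*|\ge\mu^3r/3$. Also
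\[
|x-c_n(t)+(t_*-t)(v-\dot c_n(t))|\le3r+\mu^{-3}|t_*-t|^2 .
\]
Hence $v-\dot c_n(t)$ is within $C\mu^{-3}$ of the line $\R(x-c_n(t))$. Such $v$ fill a subset of $B_{2w}(Ve_d)$ of measure at most $Cw\mu^{-3}$. This proves the last claim.
\end{proof}

The pair $(E_{f^1},E_{f^2})$ belongs to $\mathcal K$. Indeed, level $n$ generates a field bounded by $C\Theta_n^{1-1/d}\mu^{-5}$, while the other levels generate on $\mathcal C_n$ a field bounded by $CR_n^{1-d}$. The modulus of continuity follows from \eqref{ker}, for a suitable $C_N$, since velocities and densities are bounded in terms of $N$.

The map $(E^1,E^2)\mapsto(E_{f^1},E_{f^2})$ is also continuous. Flows of uniformly log-Lipschitz fields depend continuously on the field. Therefore the data converge almost everywhere along a convergent sequence in $\mathcal K$, and they are uniformly bounded with uniformly bounded support. By the Schauder--Tychonoff theorem there is a fixed point. \emph{From now on we work at this fixed point}, so that $f^1,f^2$ are weak solutions.

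\subsection{Upper bounds}
Let $\delta(t,z)=\sup_{t'\le t}(|\xi|+|\dot\xi|)(t',z)$. Fix $n\le N$, let $\eta=\e_n^2$, and consider times in $[b_{n+2},b_n]$. Only the windows of levels $n$ and $n+1$ occur in this range. Set
\[
\mathsf h(t,z,z')=\sum_{i=1,2}h_\eta\big(X^i(t,z)-X^i(t,z')\big),\qquad\Lambda(t,z)=\int\mathsf h(t,z,z')f_0(z')\dd z' .
\]
By \eqref{ker},
\begin{equation}\label{basic}
|\ddot\xi(t,z)|\le C\int\mathsf h(t,z,z')\big(\delta(t,z)+\delta(t,z')\big)f_0(z')\dd z'+\mu\eta .
\end{equation}
Since $\log(1/\eta)\le C\log\mu$, Lemma~\ref{l:size} gives
\begin{equation}\label{Lam}
h_\eta*\rho_{f^i}(t,x)\le C\log\mu+\mu^{o(1)}\sum_{j=n,n+1}\mathbf 1_{[a_j,b_j]}(t)\min\Big\{1,\frac{\ell_j^{1/2}}{|x-c_j(t)|}\Big\}^d .
\end{equation}
It also gives, for $j=n,n+1$,
\begin{equation}\label{quiet}
h_\eta*\rho_{f^i}(t,x)\le\mu^{-1}\qquad\text{if }x\in\mathcal C_j\text{ and }t\notin[a_j,b_j].
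\end{equation}

\begin{lemma}[Gr\"onwall]\label{l:gron}
Let $b_{n+2}\le t_0\le t\le b_n$. Let $\mathcal S$ be a union of sets $\sB_j$, $\sP_j$, $\sQ_j$, where $\sP_j$ and $\sQ_j$ are allowed only if $(a_j,b_j)\cap(t_0,t)=\emptyset$. Let $\|\cdot\|$ be either the supremum norm on $\mathcal S$ or the norm of $L^1(\mathcal S,f_0\dd z)$. Then
\[
\|\delta(t)\|\le\mu^{o(1)}\Big(\|\delta(t_0)\|+\mu\eta+\Big\|\int_{t_0}^t\!\int_{\mathcal S^c}\mathsf h(t',\cdot,z')\,\delta(t',z')f_0(z')\dd z'\dd t'\Big\|\Big).
\]
\end{lemma}

\begin{proof}
By \eqref{Lam}, for $z\in\mathcal S$ we have $\Lambda\le C\log\mu+\Lambda^*$ on $(t_0,t)$, where $\int\Lambda^*(t',z)\dd t'\le\mu^{-1}$. Indeed, $\Lambda^*$ is needed only for $z\in\sB_j$ with $j=n,n+1$, and such a particle passes $c_j$ with axial speed at least $V_j/2$. Now integrate \eqref{basic} in time and take norms, using the symmetry of $\mathsf h$ in the $L^1$ case. The terms not displayed in the statement are bounded by $C\log\mu\int_{t_0}^t\|\delta\|+C\mu^{-1}\|\delta(t)\|$. We conclude by Gr\"onwall's inequality, since $\exp(Cb_n\log\mu)=\mu^{o(1)}$.
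\end{proof}

Let $\mathcal Z_n=\bigcup_j(\sB_j\cup\sP_j)\cup\bigcup_{j<n}\sQ_j$. We claim that
\begin{equation}\label{crude}
\delta(b_n,z)\le\mu_n^{1/4}\,\Xi_n\qquad\text{for }z\in\mathcal Z_n .
\end{equation}
This is clear for $n=N+1$. Assume it for $n+1$. Lemma~\ref{l:gron} with $t_0=b_{n+1}$ and $\mathcal S=\mathcal Z_n\setminus\sP_n$, together with \eqref{sel} on $\sP_n$, gives
\begin{equation}\label{crude2}
\sup_{\mathcal Z_n}\delta(t)\le\mu^{o(1)}\big(\mu^{3/8}\Xi_{n+1}+\omega_n(t)\big)\qquad\text{for }t\in[b_{n+1},b_n].
\end{equation}
By \eqref{Jchoice}, this proves \eqref{crude}. In particular, the last factor in \eqref{beam} equals $1$ on $\sB_n$. Also $\delta(b_{n+2})\le\mu^{-2d}\e$ on $\mathcal Z_n\cup\sQ_n$, with the sole exception of $\sQ_{N+1}$ when $n=N$.

For $z\in\sQ_n$ we write
\[
(E^2-E^1)(t,X^2(t,z))=F^\flat(t)+F^\sharp(t),
\]
where $F^\flat$ is the contribution of $\sP_{n+1}$.

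\begin{lemma}[Force on the packet]\label{l:force}
For $z\in\sQ_n$ and $t\in[b_{n+2},b_n]$,
\begin{equation}\label{force}
\int_{b_{n+2}}^t|F^\sharp|\le\mu^{-4}\omega_n(t),\qquad|F^\flat(t)|\le\mu^{o(1)}\big(\e+\nu\omega_n(t)\big),\qquad\int_{b_{n+2}}^{b_{n+1}}|F^\flat|=o(\sigma\e).
\end{equation}
If level $n+1$ is saturated, then $|F^\flat|\le C\e$ and $F^\flat_1=(\kappa^n+o(1))\e$ on $[b_{n+1},a_n+S/\lambda]$.
\end{lemma}

\begin{proof}
Write $\mathcal E(t)=P_{n+1}+\nu\omega_n(t)$. We apply Lemma~\ref{l:gron} in three ways.

First, use the $L^1$ norm. On $[b_{n+2},b_{n+1}]$ take all beams and packets except $\sP_{n+1}$, and on $[b_{n+1},b_n]$ take all except $\sP_n$. The excluded packet is controlled by \eqref{sel}. Since $\Lambda\le\mu^{o(1)}$ and $\mathsf h$ is symmetric,
\begin{equation}\label{pass1}
\int\delta(t)f_0\dd z\le\mu^{o(1)}\mathcal E(t).
\end{equation}

Second, use the supremum norm on the beams and packets of the levels other than $n,n+1$. These are at distance at least $R/2$ from levels $n,n+1$. By \eqref{pass1}, $\delta\le\mu^{o(1)}R^{-d}\mathcal E$ on them. Their contribution to the inner integral in Lemma~\ref{l:gron}, for a label of level $n$, is therefore at most $\mu^{o(1)}R^{-2d}\mathcal E$.

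Third, use the supremum norm on $\sB_n$. A particle of $\sB_n$ and one of level $n+1$ have axial relative speed at least $V/2$, so that $\int\mathsf h\dd t\le CR^{1-d}/V\le R^{-2d}$. The packet $\sP_n$ has density at most $C\nu$. Since $R^{-2d}P_{n+1}\le\mu^{-2d}\e$, we obtain
\begin{equation}\label{pass3}
\sup_{\sB_n}\delta(t)\le\mu^{o(1)}\big(\mu^{-2d}\e+\nu\omega_n(t)\big).
\end{equation}

Now estimate $F^\sharp$ by \eqref{ker}. The beam $\sB_{n+1}$ contributes at most $\mu^{o(1)}R^{-2d}\mathcal E$ to $\int|F^\sharp|$, by its relative speed and \eqref{pass1}. The levels other than $n,n+1$ contribute the same amount. The beam $\sB_n$ is controlled by \eqref{pass3}, and $\sP_n$ contributes at most $\mu^{o(1)}\nu\omega_n$. As $\omega_n\ge\mu^{1+o(1)}\e$, the first bound in \eqref{force} follows.

Next, $|F^\flat|\le CR_{n+1}^{-d}\int_{\sP_{n+1}}|\xi|f_0\dd z$. With \eqref{pass1}, this gives the second bound. With \eqref{sel}, it gives $|F^\flat|\le C\e\,\omega_{n+1}/\Xi_{n+1}$ before $b_{n+1}$. The last integral in \eqref{force} is thus at most $C\e(\tau_{n+1}+\mu^{-1})=o(\sigma\e)$.

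Finally, let $t\in[b_{n+1},a_n+S/\lambda]$. On $\sP_{n+1}$, \eqref{basic}, \eqref{quiet}, \eqref{crude2} and \eqref{Jchoice} give $|\ddot\xi|\le\mu^{-1/2}\Xi_{n+1}$. By \eqref{sel} and $b_n=o(1)$, we get $\xi(t)=\xi(b_{n+1})+o(\Xi_{n+1})$ there. Since $R_n=o(R_{n+1})$, Taylor's formula yields
\[
F^\flat(t)=-\kappa R_{n+1}^{-d}\diag(1-d,1,\dots,1)\int_{\sP_{n+1}}\xi(b_{n+1})f_0\dd z+o(\e).
\]
Saturation and the definition of $P_{n+1}$ give the last claim.
\end{proof}

\subsection{Amplification}

\begin{lemma}[Field in the window]\label{l:field}
For $t\in[a_n,b_n]$ and $|y|,|\tilde y|\le\mu\ell$,
\[
\big|\lambda^{-2}\big(E^1(t,c_n+y)-E^1(t,c_n+\tilde y)\big)-\mathcal F(s,y)+\mathcal F(s,\tilde y)\big|\le\mathsf e(s)|y-\tilde y|+\mu\eta,
\]
where $\int_0^{JS}\mathsf e\dd s\le\mu^{-2}$.
\end{lemma}

\begin{proof}
Within $3\ell^{1/2}$ of the switching times, \eqref{ker} and \eqref{Lam} allow us to take $\mathsf e=\mu^{o(1)}$. These times have total measure at most $\mu^{o(1)}\ell^{1/2}$. At any other time, by \eqref{ker} and Lemma~\ref{l:model}(3), it suffices to prove that
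\begin{equation}\label{cmp}
h_\eta*|\rho_{f^1}-\varrho|\le\mu^{-3+o(1)}\qquad\text{on }B_{\mu\ell},
\end{equation}
in coordinates $y=x-c_n(t)$. The packet $\sP_n$ contributes at most $\mu^{o(1)}\nu$, and the other levels at most $CR^{-d}$. It remains to compare $\varrho$ with the density $\rho_{\sB}$ of the beam $\sB_n$.

A beam particle located at $y$ has $|t-t_*|\le2|y_d|/V$ and $|y'-y'_*|\le Cw|y_d|/V$. Let $H=\mu^3r$. For $|y_d|\le H$, it follows that $\vartheta(t_*)=1$ and that no switching time lies between $t$ and $t_*$. Current and initial velocities differ by at most $T\mu^{-3}$. Hence \eqref{beam} gives
\[
|\rho_{\sB}-\varrho|\le C\Theta_n\mu^{-3}+C\frac\mu\ell\,\frac{wH}V\le\mu^{-3+o(1)},
\]
and both densities vanish for $|y'|\ge2r$. For $|y_d|\ge H$, both densities are at most $C\Theta_n$. Here $\varrho$ is supported in $\{|y'|\le r\}$, and $\rho_{\sB}$ in $\{|y'|\le r+Cw|y_d|/V,\ |y_d|\le CV\}$. This region therefore contributes at most
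\[
C\Theta_n\big((r/H)^{d-1}+(w/V)^{d-1}\log(CV/H)\big)\le\mu^{-3+o(1)} .
\]
This proves \eqref{cmp}.
\end{proof}

\begin{lemma}[Amplification]\label{l:amp}
If level $n+1$ is saturated, then so is level $n$.
\end{lemma}

\begin{proof}
We show that $W=1$ on a subset of $\sQ_n$ of measure at least $|\sQ_n|/2$. Since $\kappa^n\xi_1(b_n)\ge\Xi/2$ wherever $W>0$, the claim then follows from \eqref{Jchoice}.

Primes denote derivatives in $s$. Within a cycle, with $s$ measured from its start, write a solution of $q''=\alpha q+\Phi$ as $(q,q')=\mathsf x\,(u_1,u_1')+\mathsf y\,(u_2,u_2')$. By Lemma~\ref{l:model}(1),
\begin{equation}\label{voc}
\mathsf x'=-\mu u_2\Phi,\qquad\mathsf y'=\mu u_1\Phi,\qquad|q|+|q'|\le\sqrt2\,(|\mathsf x|+|\mathsf y|).
\end{equation}
The pair $(q,\mu q')$ equals $(\mathsf x,\mathsf y)$ at the start of the cycle and $(\mathsf y,-\mathsf x)$ at its end.

\emph{Step 1: confinement.} Let $z\in\sQ_n$ and $y=X^1-c_n$. By Lemma~\ref{l:field} with $\tilde y=0$, as long as $|y|\le\mu\ell/2$ we have $y''=\mathcal F(s,y)$ up to an error whose $L^1$ norm is at most $\mu^{-2}(\ell+\sup|y|)$. The sawtooth term changes $\mathsf x$ and $\mathsf y$ by at most $\Gamma/k=\ell$ per cycle. By \eqref{voc} and Lemma~\ref{l:model}(2), throughout the window
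\[
|y_1|\le C\ell,\qquad|y_i|+|y_i'|\le\mu^{o(1)}\ell\quad(i\ge2),
\]
and $|y_1'(jS)|\le C\ell/\mu$ for each $j$. So at time $jS$ the image of $\sQ_n$ lies in a box of measure $\mu^{o(1)}|\sQ_n|$. The part of this box where
\[
\operatorname{dist}\big(ky_1,\tfrac12+\mathbb Z\big)<2\mu^{-1/10}
\]
has relative measure at most $C\mu^{-1/10}$. We discard the labels that fall in it for some $j<J$. As the flow preserves measure, at least half of $\sQ_n$ is left. We fix a remaining label.

While $\theta\ne0$, the coordinate $y_1$ moves by at most $C\ell/\mu$, so $ky_1$ moves by $O(\mu^{-7/10})$. As long as $|\xi|\le4\Xi$, we also have $k|\xi|\le\mu^{-1}$. Hence, while $\theta\ne0$, both $ky_1$ and $k(y_1+\xi_1)$ lie in the same interval on which $g'=1$.

\emph{Step 2: before the window.} On $[b_{n+2},a_n]$, \eqref{ker} and \eqref{quiet} give $|\ddot\xi-F^\flat-F^\sharp|\le C\mu^{-1}|\xi|+\mu\eta$. Since $\delta(b_{n+2})\le\mu^{-2d}\e$, Lemma~\ref{l:force} yields
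\[
\delta(a_n)\le C\sigma\e\le\mu^{-1+o(1)}\omega^0,\qquad\dot\xi_1(a_n)=(\kappa^n+o(1))\,\sigma\e .
\]
Let $(\mathsf x_j,\mathsf y_j)=(\xi_1,\mu\xi_1')(jS)$. We have shown that
\begin{equation}\label{init}
|\mathsf x_0|\le\mu^{-1+o(1)}\omega^0,\qquad\mathsf y_0=(\kappa^n+o(1))\,\omega^0 .
\end{equation}

\emph{Step 3: the cycles.} We argue by continuity, assuming $|\xi|+|\xi'|\le4\omega_n$. By Step 1 and Lemma~\ref{l:field},
\[
\xi''=A\xi+\theta\xi_1e_1+\phi,
\]
where $\phi$ consists of $\lambda^{-2}(F^\flat+F^\sharp)$ and the error in that lemma. Let $I_j=\int|\phi|\dd s$ over cycle $j$. By Lemma~\ref{l:force},
\[
\mu I_0\le\mu^{-1+o(1)}\omega^0+C\mu\tau\e/\lambda=o(\omega^0),\qquad\mu I_j\le\mu^{-1+o(1)}\omega^j+\mu^{1+o(1)}\e=o(\omega^j)\quad(j\ge1).
\]
Here we used $\tau=o(\sigma)$ for the first estimate and $\omega^j\ge\Gamma\omega^0$ for the second. By Lemma~\ref{l:model}(2), the components $\xi_i,\xi_i'$ with $i\ge2$ are at most $\mu^{-1+o(1)}\omega^j$ in cycle $j$.

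During the first $\mu^{-1/2}$ units of the cycle we have $u_1=\cos s$, $\mu u_2=\sin s$ and $\xi_1''=-(1-\theta)\xi_1+\phi_1$. Thus
\[
\xi_1=\mathsf x_j+O(\mu^{-1})(|\mathsf x_j|+|\mathsf y_j|)+O(\mu^{-1/2}I_j)
\]
there. Inserting $\Phi=\theta\xi_1+\phi_1$ in \eqref{voc} and using $\mu\int_0^S\theta=\Gamma$, we find
\begin{align*}
\mathsf x_{j+1}&=\mathsf y_j+\Gamma\mathsf x_j+o(|\mathsf x_j|+|\mathsf y_j|)+O(\mu I_j),\\
\mathsf y_{j+1}&=-\mathsf x_j+o(|\mathsf x_j|+|\mathsf y_j|)+O(\mu I_j).
\end{align*}
In the same way, $|\mathsf x|+|\mathsf y|\le(1+o(1))(\Gamma|\mathsf x_j|+|\mathsf y_j|)+O(\mu I_j)$ throughout the cycle. Starting from \eqref{init}, induction on $j$ gives
\[
\mathsf x_{j+1}=(\kappa^n+o(1))\,\omega^j,\qquad\mathsf y_{j+1}=o(\omega^j),\qquad|\xi|+|\xi'|\le2\omega^j\ \text{ in cycle }j .
\]
This closes the continuity argument. For $j=J-1$ we obtain $|\xi(b_n)-\kappa^n\Xi e_1|+|\dot\xi(b_n)|=o(\Xi)$. Hence $W=1$.
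\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:casc}]
By Lemma~\ref{l:amp}, level $n_0$ is saturated. Choose $\varphi=x_1$ on $\{|x-R_{n_0}e_1|\le1,\ |v|\le1\}$, with support in $\{|x-R_{n_0}e_1|\le2,\ |v|\le2\}$. Only $\sP_{n_0}$ meets this support. The required identity thus holds with $t_N=b_{n_0}$ and $P=P_{n_0}$.

The two data differ only at level $N+1$, whose mass tends to $0$. On level $n$ we have $|x|+|v|\le CV_n$, so the moment bound follows from Lemma~\ref{l:size}. The levels have disjoint spatial supports, and therefore
\[
\|\rho_{f^i}(t)\|_{L^p}^p\le\sum_n(C\Theta_n)^pe^{-p_n}\le(C\Theta(p))^p\sum_n\max\{1,p_n/p\}^{3p}e^{-p_n}\le(C\Theta(p))^p .
\]
In the last step we used $\max\{1,p_n/p\}^3e^{-p_n/(2p)}\le C$.
\end{proof}

\section{Proofs of the main results}\label{s:proofs}

\subsection{Proof of Theorem~\ref{t:stab}}
Let $\iota=1$ in case (a) and $\iota=0$ in case (b). Define
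\[
\phi(r)=\inf_{p\ge d+1}p^\iota\,\Theta(p)\,r^{1-d/p},\qquad\Phi(r)=\int_0^r\phi .
\]
The function $\phi$ is continuous, concave and non-decreasing. For small $r$, the choice $p=\log(1/r)$ gives $\Phi(r)\le r\phi(r)\le e^dr^2p^\iota\Theta(p)$. Hence $\int_{0^+}\Phi^{-1/2}=+\infty$ in both cases.

Let $w_0=\wass(f_1(0),f_2(0))$, which we may assume finite. Glue $\boldsymbol\eta_{f_1}$ and $\boldsymbol\eta_{f_2}$ along an optimal plan between the data. This gives a probability measure $\pi$ on pairs $(X_1,X_2)$ of trajectories. For $\delta>0$ set
\[
D=X_1-X_2,\qquad u(t)=\delta+|D(0)|+\int_0^t|\dot D|,\qquad\mathcal U=\int u\dd\pi .
\]
We mark an independent copy of the pair by a tilde, so that
\[
\ddot D=\kappa\int\big(K(X_1-\tilde X_1)-K(X_2-\tilde X_2)\big)\dd\tilde\pi .
\]
We claim that, with $w=w_0+\delta$,
\begin{equation}\label{U}
\dot{\mathcal U}(t)\le w+C\,\mathcal U(t)+C\int_0^t\phi(\mathcal U).
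\end{equation}

In case (a) we argue as in \cite{M,CISS}. Apply \eqref{ker} with $\eta=|x-y|\le1$ and H\"older's inequality, noting that $\|h_\eta\|_{L^{p'}}\le Cp\,\eta^{-d/p}$. Together with the boundedness of $|K|*\rho_{f_i}$, this gives
\[
\int|K(x-z)-K(y-z)|\,\rho_{f_i}(z)\dd z\le C\phi(|x-y|)\qquad\text{for all }x,y .
\]
Insert $K(X_2-\tilde X_1)$ in the formula for $\ddot D$, and use this bound once for each $i$. Jensen's inequality gives $\int|\ddot D|\dd\pi\le C\phi(\mathcal U)$, and \eqref{U} follows.

In case (b), let $Y=X_1-\tilde X_1$, $U=\dot Y$, $Z=D-\tilde D$ and $\e=u+\tilde u$. Then $|Z|\le\e$, $|\dot Z|\le\dot\e$ and $|\dot U|\le C$. Set
\[
m_\e(y)=|K(y)-K_\e(y)|=\frac{\e^2}{|y|(|y|^2+\e^2)} .
\]
We have $\e j_\e+\e^2\langle\cdot\rangle^{-3}\le Cm_\e$ and $|\nabla^2K_\e|\le C\langle\cdot\rangle^{-3}$. By Taylor's formula and Lemma~\ref{l:canc},
\begin{align*}
K(Y)-K(Y-Z)&=\nabla K_\e(Y)Z+O\big(m_\e(Y)+m_\e(Y-Z)\big)\\
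&=\frac{\mathrm d}{\mathrm dt}(\psi Z)+O\big(m_\e(Y)+m_\e(Y-Z)+(\e+|U|\dot\e)\,h(Y,U)\big).
\end{align*}
We integrate in time and then with respect to $\tilde\pi$ and $\pi$. The weights are symmetric in the two copies. So Lemma~\ref{l:w}, applied to $f_1$, gives
\[
\iint|\psi Z|\le C\,\mathcal U,\qquad\iint(\e+|U|\dot\e)\,h\le C(\mathcal U+\dot{\mathcal U}).
\]
For $r\le1$ and $p\ge3$ we have $\|m_r\|_{L^{p'}}\le Cr^{1-2/p}$, and $m_r\le r^2$ outside $B_1$. For $r\ge1$ we use $m_r\le|K|$. Hence $m_r*\rho_{f_i}\le C\phi(r)$ for all $r$. Since $m_\e\le4(m_u+m_{\tilde u})$ and $Y-Z=X_2-\tilde X_2$, symmetry and Jensen's inequality give
\[
\iint\big(m_\e(Y)+m_\e(Y-Z)\big)\le C\phi(\mathcal U).
\]
As $\mathcal U$ is non-decreasing, \eqref{U} follows.

Let $\mathcal V(0)=w$ and let $\dot{\mathcal V}$ be the right-hand side of \eqref{U}. Then $\mathcal U\le\mathcal V$, $\dot{\mathcal V}(0)\le Cw$ and $\ddot{\mathcal V}\le C\dot{\mathcal V}+C\phi(\mathcal V)$. As in \cite[Lem.~2.1]{CISS}, we multiply by $\dot{\mathcal V}$ and apply Gr\"onwall's inequality to get
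\[
\dot{\mathcal V}\le C\big(w+\sqrt{\Phi(\mathcal V)}\big),\qquad\int_w^{\mathcal V(T)}\frac{\mathrm dr}{w+\sqrt{\Phi(r)}}\le CT .
\]
Thus $\mathcal V+\dot{\mathcal V}$ is bounded by a function of $w$ that tends to $0$ with $w$. Since $\wass(f_1(t),f_2(t))\le\mathcal V+\dot{\mathcal V}$, we conclude by letting $\delta\to0$. If $\iota=0$ and $\Theta$ is bounded, then $\phi(r)\le Cr$ and the bound is linear.\qed

\subsection{Proof of Theorem~\ref{t:rep}}
We use two standard facts, valid in any dimension.

The first is the theory of DiPerna--Lions \cite{DL}. Let $E\in L^1_tW^{1,1}_\loc\cap L^1_tL^\infty_x$. Then non-negative solutions in $L^\infty_t(L^1\cap L^\infty)$ of the linear equation with field $(v,E)$ are unique, and are transported by the measure-preserving regular Lagrangian flow. They are stable in $C([0,T];L^1)$ when the fields converge in $L^1_\loc$ and the data converge in $L^1$, with uniform $L^\infty$ bounds on the data. Under \eqref{cls}, $E_f$ has the required regularity.

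The second is compactness. Let $f^n$ be weak solutions, bounded in $L^\infty_t(L^1\cap L^\infty)$, such that $\{f^n(t)\}_{n,t}$ is tight. The fields are bounded in $L^\infty_tL^1_\loc$, so the equation gives equicontinuity in time. A subsequence therefore converges narrowly, uniformly in $t$. Convolution with $K$ turns this into convergence of the fields in $L^1_\loc$, and so the limit is a weak solution.

\emph{Step 1: a priori bound.} Let $f$ be a bounded weak solution satisfying \eqref{cls}, and let $M=\|f_0\|_{L^1}+\|f_0\|_{L^\infty}$. Apply Lemma~\ref{l:disp} with $f_1=f_2=f$ and $g=f(\min I)$, and let $\e\to0$. On short intervals we get
\[
\int_I\|\rho_f\|_{L^{9/4}}\le C_M|I|^{3/7},\qquad\text{hence}\qquad\int_I(1+2\sa_f)\le C_M|I|^{3/7}.
\]
So an interval with $\int_I(1+2\sa_f)=c_M$ has length at least some $\tau_M>0$. Every interval of length at most $\tau_M$ is therefore short, and
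\begin{equation}\label{apriori}
\int_0^T\big(\|\rho_f\|_{L^{9/4}}+\sa_f\big)\dd t\le C_M(1+T).
\end{equation}

\emph{Step 2: uniqueness.} Let $f_1,f_2$ be two such solutions which agree at the left endpoint $t_0$ of a short interval $I$. It suffices to show that they agree on $I$. By \eqref{apriori}, $\rho_{f_i}\in L^1_tL^2_x$.

The difference $e=E_{f_2}-E_{f_1}$ belongs to $L^1(I;L^2)$. To see this, split $K=(K-K_1)+K_1$. The first part is in $L^1$. For the second, $\nabla K_1\in L^2$, and trajectories of $E_{f_1}$ and $E_{f_2}$ with the same initial point stay within $|I|\int_I\sa$ of each other.

Let $X_\theta$ be the flow of Section~\ref{ss:conj}, let $g=f_1(t_0)$, and let $\sigma_\theta(t)=X_\theta(t,\cdot)_\#g$. Duhamel's formula gives
\[
\partial_\theta X_\theta(t)=\int_{t_0}^tG(t,s)\,(j_\e*e)(s,X_\theta(s))\dd s .
\]
For $\varphi\in C_c^\infty(\R^2)$, Lemma~\ref{l:resp} yields
\[
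\Big|\int\varphi\,(\sigma_1-\sigma_0)(t)\dd x\Big|\le\int_0^1\!\int|\nabla\varphi(X_\theta(t))|\,|\partial_\theta X_\theta(t)|\,g\dd z\dd\theta\le C\|\nabla\varphi\|_{L^2}\int_{t_0}^t\|e(s)\|_{L^2}\dd s,
\]
with $C$ independent of $\e$. As $\e\to0$, we have $\sigma_0\to\rho_{f_1}$ and $\sigma_1\to\rho_{f_2}$ in $L^1$. By Plancherel's theorem,
\[
\|e(t)\|_{L^2}=2\pi\|\rho_{f_2}(t)-\rho_{f_1}(t)\|_{\dot H^{-1}}\le C\int_{t_0}^t\|e(s)\|_{L^2}\dd s .
\]
Hence $e=0$ on $I$, and so $f_1=f_2$ on $I$.

\emph{Step 3: existence and continuity.} Let $f^n$ be bounded weak solutions satisfying \eqref{cls}, whose data are bounded in $L^\infty$ and converge to $f_0$ in $L^1$. Such a sequence exists, because non-negative data in $C_c^\infty$ have global classical solutions \cite{UO}. By \eqref{apriori}, velocities change by a uniformly bounded amount along trajectories, which gives tightness. Every limit point is a bounded weak solution with datum $f_0$, and lies in the class \eqref{cls} by \eqref{apriori} and Fatou's lemma. By Step 2 the whole sequence converges, and by \cite{DL} it does so in $C([0,T];L^1)$.

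\emph{Step 4: finite energy.} We use Serre's compensated integrability inequality \cite{S1,S2}. It states that if $\mathsf A\in L^1(\R^3)$ takes symmetric positive semi-definite $3\times3$ values and $\operatorname{Div}\mathsf A\in L^1$, then
\[
\int(\det\mathsf A)^{1/2}\le C\|\operatorname{Div}\mathsf A\|_{L^1}^{3/2}.
\]
Let $f$ be a bounded weak solution with bounded kinetic energy. By velocity interpolation $\rho_f\in L^\infty_t(L^1\cap L^2)$. Hence $E_f\in L^\infty_t(L^2+L^\infty)$ and $\rho_fE_f\in L^1$. The tensor $\mathsf A=\int(1,v)\otimes(1,v)f\dd v$ satisfies $\operatorname{Div}_{t,x}\mathsf A=(0,\rho_fE_f)$.

Moreover, $\det\mathsf A=\rho_f^3\det\Sigma$, where $\Sigma$ is the covariance matrix of the probability density $f/\rho_f$ in $v$. By Chebyshev's inequality, an ellipse of area $4\pi\sqrt{\det\Sigma}$ carries at least half of this probability. So $\sqrt{\det\Sigma}\ge c\rho_f/\|f\|_{L^\infty}$. Apply Serre's inequality to $\chi(t)\mathsf A$, with cutoffs $\chi\uparrow\mathbf 1_{(0,T)}$ of total variation $2$. We obtain $\rho_f\in L^{5/2}((0,T)\times\R^2)$, which implies \eqref{cls}.\qed

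\begin{remark}[Exponential moments in the attractive case]
Step 4 does not use the sign of $\kappa$. So, for $d=2$ and $\kappa=-1$, velocities change by a bounded amount along the trajectories of any bounded finite-energy solution. If $\int e^{c|v|}f_0<+\infty$ for some $c>0$, velocity interpolation then gives $\|\rho_f\|_{L^p}\lesssim p^2$. By Theorem~\ref{t:stab}(b), the solution is unique among bounded finite-energy solutions. The corresponding criterion from \cite{M} requires $\int e^{c|v|^2}f_0<+\infty$.
\end{remark}

\subsection{Proof of Theorem~\ref{t:non}}
Take the solutions of Proposition~\ref{p:casc}. They are uniformly bounded, and tight by \eqref{bounds}. Along a subsequence, $t_N\to t_\infty$ and $f^i_N\to f^i$ narrowly, uniformly in time. The limits are bounded weak solutions satisfying \eqref{bounds}. They have the same datum, while
\[
\Big|\int\varphi\,\big(f^2(t_\infty)-f^1(t_\infty)\big)\dd x\dd v\Big|=P>0 .
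\]
Their fields belong to $L^\infty_tW^{1,1}_\loc\cap L^\infty$, so they are transported by their regular Lagrangian flows \cite{DL}.\qed

\begin{thebibliography}{99}
\bibitem{AC} L. Ambrosio and G. Crippa, \emph{Continuity equations and ODE flows with non-smooth velocity}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{144} (2014), 1191--1244.
\bibitem{BBGL} J. Bennett, N. Bez, S. Guti\'errez and S. Lee, \emph{On the Strichartz estimates for the kinetic transport equation}, Comm. Partial Differential Equations \textbf{39} (2014).
\bibitem{CP} F. Castella and B. Perthame, \emph{Estimations de Strichartz pour les \'equations de transport cin\'etique}, C. R. Acad. Sci. Paris S\'er. I \textbf{322} (1996).
\bibitem{CISS} G. Crippa, M. Inversi, C. Saffirio and G. Stefani, \emph{Existence and stability of weak solutions of the Vlasov--Poisson system in localised Yudovich spaces}, Nonlinearity \textbf{37} (2024), 095015; arXiv:2306.00523.
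\bibitem{DL} R. J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. \textbf{98} (1989), 511--547.
\bibitem{G} O. Glass, \emph{On the controllability of the Vlasov--Poisson system}, J. Differential Equations \textbf{195} (2003).
\bibitem{HM} T. Holding and E. Miot, \emph{Uniqueness and stability for the Vlasov--Poisson system with spatial density in Orlicz spaces}, Contemp. Math. \textbf{710} (2018); arXiv:1703.03046.
\bibitem{HWX} F. Huang, J. Wu and H. Xiong, \emph{Sharp nonuniqueness for the three-dimensional Vlasov--Poisson system}, arXiv:2612.09784.
\bibitem{I} M. Iacobelli, \emph{Non-uniqueness for the forced one-dimensional Vlasov--Poisson equation}, arXiv:2610.31629.
\bibitem{JR} J. Junn\'e and A. Rege, \emph{Stability estimates in kinetic Wasserstein distances for the Vlasov--Poisson system with Yudovich density}, arXiv:2503.07122.
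\bibitem{LP} P.-L. Lions and B. Perthame, \emph{Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system}, Invent. Math. \textbf{105} (1991), 415--430.
\bibitem{L} G. Loeper, \emph{Uniqueness of the solution to the Vlasov--Poisson system with bounded density}, J. Math. Pures Appl. \textbf{86} (2006), 68--79.
\bibitem{M} E. Miot, \emph{A uniqueness criterion for unbounded solutions to the Vlasov--Poisson system}, Comm. Math. Phys. \textbf{346} (2016), 469--482.
\bibitem{N} Q.-H. Nguyen, \emph{Local well-posedness for Vlasov--Poisson with $L^{d+}$ initial density and fractional velocity regularity}, arXiv:2607.24400.
\bibitem{PW} P. Petersen and G. Wei, \emph{Relative volume comparison with integral curvature bounds}, Geom. Funct. Anal. \textbf{7} (1997).
\bibitem{P} K. Pfaffelmoser, \emph{Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data}, J. Differential Equations \textbf{95} (1992), 281--303.
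\bibitem{R} R. Robert, \emph{Unicit\'e de la solution faible \`a support compact de l'\'equation de Vlasov--Poisson}, C. R. Acad. Sci. Paris S\'er. I \textbf{324} (1997).
\bibitem{S1} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018), 1209--1234.
\bibitem{S2} D. Serre, \emph{Compensated integrability. Applications to the Vlasov--Poisson equation and other models of mathematical physics}, J. Math. Pures Appl. \textbf{127} (2019), 67--88.
\bibitem{UO} S. Ukai and T. Okabe, \emph{On classical solutions in the large in time of two-dimensional Vlasov's equation}, Osaka J. Math. \textbf{15} (1978), 245--261.
\end{thebibliography}

\end{document}
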